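# Provenance for Games with Budgets: Convexity and the Price of Alternation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semiring provenance can compute what a strategy in a game costs, and it can record which moves a strategy needs. This paper studies the combined question: which sets of moves let a player win within a given budget? The answer is a monotone Boolean function, and we determine how large its provenance circuits, that is, its monotone circuits, have to be.

We prove that numbers can be eliminated from convex monotone computations. If a circuit of size $s$ with convex, non-decreasing, efficiently computable gates separates two sets of Boolean inputs with $p$ bits of precision, then so does a monotone Boolean circuit of size polynomial in $s$ and $p$. This covers the tropical, Viterbi and counting semirings, and it extends a theorem of Beimel and Weinreb from one weighted sum to arbitrary circuits. For $r$ alternating stages of convex and concave gates the size is $(s+p)^{O(r)}$, and we show that the exponent must grow linearly with $r$.

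For the worst-case cost in a two-player game, the naive construction that counts down the budget is essentially optimal. Hence mean-payoff, energy and simple stochastic games require monotone circuits of exponential size. Together, the two bounds show that no small circuit over any of the above semirings decides worst-case costs.

## 1 Introduction

Provenance analysis asks how the truth of a statement depends on the atomic facts. In the semiring framework [GKT07, DGNT21], one annotates the facts with semiring values and evaluates the statement in the semiring. Numerical semirings yield costs, confidence scores or numbers of proofs. Semirings of polynomials tell us which combinations of facts suffice. These polynomials are often exponentially long, so they are stored as circuits [DMRT14]. The most basic case is the semiring $\mathsf{PosBool}[X]$ of monotone Boolean functions, whose circuits are the monotone circuits of complexity theory.

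Grädel, Lücking and Naaf [GLN24] carried out such an analysis for Büchi games and found that it runs into difficulties with costs. The tropical semiring charges a strategy for all of its plays at once. One would rather pay only for the most expensive play, but that takes three operations, $\min$, $\max$ and $+$, and a semiring has two. They suggest that cost analysis is a general limitation of the method. Their argument, however, concerns one way of valuing strategies. It does not exclude that some other small circuit tells us which moves suffice to win within a budget $B$.

This question is non-trivial even for the tropical measure. Comparison with $B$ is not a homomorphism into the Boolean semiring, and in database provenance such comparisons are kept as unevaluated tokens [ADT11]. The obvious way to remove them is to count down the remaining budget. This multiplies the circuit size by $B$, which is exponential in the length of the numbers.

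We resolve the question for both cost measures. The deciding property is convexity. Consider a circuit of size $s$ with efficiently computable, non-decreasing real gates, arranged in $r$ stages, each of which is convex or concave. Our *Threshold Elimination Theorem* says that a comparison of its output with a threshold, to $p$ bits of precision, can be carried out by a monotone Boolean circuit of size $(s+p)^{O(r)}$. Our *Budget Theorem* gives a matching lower bound for acyclic games. These results have the following consequences.

**Thresholds in semirings.** Every threshold of a tropical or Viterbi circuit has a monotone circuit of polynomial size, whatever the constants. For the counting semiring $\mathbb N$, the size is polynomial in the circuit size and the bit length of the threshold. Thus there are polynomial monotone circuits for comparing with a threshold the length of a shortest path, the number of paths in an acyclic graph, or the largest eigenvalue of a graph.

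**Budgets in games.** Under the tropical measure, winning a Büchi game within a budget has provenance circuits of polynomial size. Under the worst-case measure, size $B^{1-\varepsilon}$ is needed, already for acyclic games with $(\log B)^{O(1)}$ moves. It follows that no circuit of subexponential size over the above semirings decides worst-case costs.

**Quantitative games.** Mean-payoff, energy and simple stochastic games with $|E|$ moves require monotone circuits of size $2^{|E|^{\Omega(1)}}$. For one player, mean-payoff games and acyclic stochastic games have polynomial ones. Mean-payoff games are now known to be solvable in strongly polynomial time (see [Com26] and the references there), so these algorithms have no monotone counterpart. Earlier lower bounds for these games concern particular methods, such as value iteration over universal graphs [FGO20].

The closest precursor of the upper bound is due to Beimel and Weinreb [BW06], who constructed polynomial monotone circuits for the functions $[\sum_i w_ix_i\ge\theta]$ with $w_i\ge0$. For general tropical and arithmetic circuits, we know only of the standard simulation that tests whether the value differs from the semiring's zero (see [Juk15]). Inspecting large numbers at many scales through small residues is an idea from threshold circuits [GHR92]. We combine it with tangent planes and with a local search over the scales.

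For the lower bound, the difficulty is that games have small monotone *real* circuits. Methods that also apply to that model, such as those of [Pud97, GGKS20], cannot suffice. Rosenbloom [Ros97] separated real from Boolean circuits by counting, and de Rezende et al. [RMN+20] gave an explicit separation for formulas. We use the decomposition into spread sets and the removal of exceptional inputs from lifting theorems [GPW17, GGKS20, LMM+22], and add a step that shifts potentials. The hard instances are related in spirit to coloured polynomial local search [KST07].

## 2 Games, Costs and Budgets

A Büchi game $\mathcal G=(V,V_0,V_1,E,F)$ is played on a finite graph from an initial position $v_0$. Player $\sigma$ moves at the positions in $V_\sigma$, and Player 0 wins a play if it visits $F$ infinitely often. As in [GLN24], we identify a strategy $\mathcal S$ of Player 0 with the tree of its plays. We write $\#_e(\mathcal S)\in\mathbb N\cup\{\infty\}$ for the number of occurrences of the move $e$ in this tree.

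Every move $e$ has a cost $c(e)\ge0$, and a set $X$ of moves of Player 0 is *optional*. An assignment $x\in\{0,1\}^X$ says which optional moves are present.

**Definition 2.1.** The *total cost* of $\mathcal S$ is $\sum_e\#_e(\mathcal S)\,c(e)$, where $\infty\cdot0=0$. Its *worst-case cost* is the supremum, over its plays, of the sum of the costs along the play. We put $\mathrm{Sum}_B(x)=1$ if Player 0 has a winning strategy of total cost at most $B$ that uses no absent move. The function $\mathrm{Worst}_B$ is defined in the same way for the worst-case cost.

Both functions are monotone and hence elements of $\mathsf{PosBool}[X]$.

**Example 2.2.** Player 1 chooses one of two positions. From the first, Player 0 reaches the target at cost 3 or by a free optional move $a$. From the second, she reaches it at cost 2 or by a free optional move $b$. The target has a free self-loop. Then $\mathrm{Sum}_3=a\lor b$, whereas $\mathrm{Worst}_3=1$. ⌟

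We call a game *acyclic* if its only cycle is a free, non-optional self-loop at its unique target position. It has *$r$ rounds* if every path to the target splits into at most $r$ segments, in each of which only one player moves.

## 3 A Short Tour of Provenance Circuits

### 3.1 Circuits

All circuits have fan-in at most two, and the size of a circuit is its number of nodes. A *provenance circuit* over a semiring $\mathbb K$ has variables from $X$ and constants from $\mathbb K$ at its leaves, and the operations of $\mathbb K$ at its inner nodes. We evaluate it at $x\in\{0,1\}^X$ by reading 0 and 1 as the neutral elements of $\mathbb K$. Its *threshold functions* are the Boolean functions $[C(x)\ge\theta]$, taken in the natural order of $\mathbb K$.

In the tropical semiring $\mathbb T=([0,\infty],\min,+,\infty,0)$, a variable thus costs 0 if it is present and $\infty$ if it is absent. A threshold function says that the cost is at most $\theta$. In $\mathbb T$, and in the isomorphic Viterbi semiring $([0,1],\max,\cdot,0,1)$, we also allow gates for the infinitary power $a^\infty$. In $\mathbb T$ it maps the cost 0 to 0 and all other costs to $\infty$.

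A *monotone circuit* is a provenance circuit over the Boolean semiring. It *separates* $U^+$ from $U^-$ if it accepts all inputs in $U^+$ and rejects all inputs in $U^-$.

### 3.2 Protocols

We construct monotone circuits through the dag-like version [Raz95, Sok17] of the game of Karchmer and Wigderson [KW90]. Alice holds $x\in U^+$ and Bob holds $y\in U^-$. They look for a *solution*, which is a variable $e$ with $x_e=1$ and $y_e=0$.

**Definition 3.1.** A *protocol* has a finite, linearly ordered set of states. Each state $q$ has a rectangle $U_q^+\times U_q^-$ of input pairs, and the first state has all of $U^+\times U^-$. On a pair in the rectangle of $q$, the players communicate deterministically. The transcript determines either a solution or a later state whose rectangle contains the pair.

**Lemma 3.2** ([Raz95])**.** *A protocol with $Q$ states and at most $c$ bits of communication per state yields a monotone circuit of size $O(Q2^c)$ that separates $U^+$ from $U^-$.*

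*Proof.* Go through the states from last to first, and through the communication tree of each state from the leaves to the root. For every node with a non-empty rectangle, we construct a gate that separates the two sides of the rectangle. At a leaf, take the solution variable or the gate of the later state. At an inner node, take the disjunction of the children's gates if Alice speaks, and their conjunction if Bob speaks. ∎

We describe a state by the data it stores. If every stored fact concerns the input of only one player, the pairs satisfying these facts form a rectangle.

## 4 Eliminating Thresholds

### 4.1 The Theorem

Fix a finite set $\mathfrak F$ of functions $\mathbb R^2\to\mathbb R$ that are non-decreasing and 1-Lipschitz in each argument. We require that they are efficiently computable: at dyadic arguments of length $\ell$, they can be approximated within $2^{-\ell}$ in time polynomial in $\ell$. Our applications use
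$$u+v,\qquad \tfrac12(u+v),\qquad \max(u,v),\qquad \log_2(2^u+2^v),\qquad \min(u,v).$$
The first four functions are convex. The first two and the last are concave.

**Definition 4.1.** In a *numerical circuit*, every leaf computes a non-decreasing real function of one Boolean variable, possibly a constant. Every inner node $g$ applies some $\varphi_g\in\mathfrak F$ to its children $g_1,g_2$.

The circuit has *$r$ stages* if we can assign stage 0 to the leaves and stages $1,\dots,r$ to the inner nodes such that

- no child has a higher stage than its parent, and
- the functions in any one stage are all convex or all concave.

A single stage may have any depth.

**Theorem 4.2** (Threshold Elimination)**.** *Let $C$ be a numerical circuit of size $s$ with $r\ge1$ stages, and let $p\ge1$ be an integer such that all nodes take values in $[-2^p,2^p]$. Suppose that*
$$C(x)\ge C(y)+2^{-p}\qquad\text{for all }x\in U^+,\ y\in U^-.$$
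*Then a monotone circuit of size $(s+p)^{O(r)}$ separates $U^+$ from $U^-$. The implied constant depends only on $\mathfrak F$.*

If the players could store exact values, they would walk from the output to a leaf, always staying at a node where Alice's value exceeds Bob's. They can afford only logarithmically many digits. They therefore work at one scale and assume that their values agree at all coarser scales. Convexity ensures that they find either a solution or a violation of this assumption. A violation sends them to a coarser scale, and there are only polynomially many scales.

### 4.2 Proof of the Threshold Elimination Theorem

We may assume that $r\le s$ and that $U^+$ and $U^-$ are non-empty. Let $a_g$ and $b_g$ be the values of node $g$ on Alice's and Bob's input. Let $\Lambda$ be the power of two with $128s\le\Lambda<256s$. We first describe the protocol and count its states at the end.

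**Readings.** A *unit* is a number $\eta=2^j$ with $j\in\mathbb Z$. To *read* node $g$ with unit $\eta$, the players form the integers
$$z=\lfloor a_g/\eta\rfloor,\qquad z'=\lfloor b_g/\eta\rfloor$$
and exchange their residues modulo $\Lambda$. The *reading* is the integer $d\in(-\Lambda/2,\Lambda/2]$ with $d\equiv z'-z\pmod\Lambda$. Since $|d|\le|z'-z|$, we have
$$|b_g-a_g|>\eta\,(|d|-1).\tag{1}$$
The reading is *large* if $|d|\ge\Lambda/16$. By (1), a large reading has a unit smaller than $2^{p+1}$.

After a reading, Alice knows $z+d$ and Bob knows $z'$. An *error position* of the reading is an index $i\ge0$ at which the binary digits of these two integers differ. We write negative integers in two's complement.

**Lemma 4.3.** *From an error position of a reading, the players can reach a large reading of the same node with a larger unit.*

*Proof.* Since $z+d\equiv z'\pmod\Lambda$, every error position $i$ satisfies $2^i\ge\Lambda$. As long as $i-1$ is an error position too, the players replace $i$ by $i-1$. When they stop, digit $i$ differs and digit $i-1$ agrees. Hence
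$$z'-(z+d)\equiv2^i+t\pmod{2^{i+1}},$$
where $t$ is a multiple of $\Lambda$ with $|t|<2^{i-1}$. As $|d|\le\Lambda/2\le2^{i-1}$, it follows that $|t+d|\le2^{i-1}$. So $z'-z$ has distance at least $2^{i-1}$ from every multiple of $2^{i+1}$.

The players now multiply the unit by $D=2^{i+1}/\Lambda\ge2$. The new integers are $\lfloor z/D\rfloor$ and $\lfloor z'/D\rfloor$, and their difference is within 1 of $(z'-z)/D$. The new reading therefore has absolute value at least $\Lambda/4-1$. ∎

**Tangents.** We call Alice the *guide* of the convex stages and Bob the guide of the concave stages. A stage that is both counts as convex. For each node $g$ of the stage, the guide fixes a tangent plane to $\varphi_g$ at their own pair of arguments. The plane lies below the graph in the convex case and above it in the concave case. Its slopes $\alpha_{g,1},\alpha_{g,2}$ belong to $[0,1]$.

In both cases, $b_g-a_g\ge\sum_i\alpha_{g,i}(b_{g_i}-a_{g_i})$. If the readings violate this inequality by more than a rounding error, one of them is wrong. The next lemma says that the players can locate the error.

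**Lemma 4.4.** *Suppose that $g,g_1,g_2$ have readings $d_0,d_1,d_2$ with units $\eta_0,\eta_1,\eta_2$, and that*
$$\eta_0(d_0+2)<\sum_{i=1,2}\alpha_{g,i}\,\eta_i(d_i-1).\tag{2}$$
*Then the players can find an error position of one of these readings.*

*Proof.* Let $\mathbf z,\mathbf z',\mathbf d\in\mathbb Z^3$ collect the integers of the three readings. In the convex case, define
$$T(\boldsymbol\zeta)=\eta_0(\zeta_0+1)-\varphi_g(\eta_1\zeta_1,\eta_2\zeta_2).$$
Monotonicity gives $T(\mathbf z')\ge0$. Alice's tangent and (2) give
$$\varphi_g\big(\eta_1(z_1+d_1),\,\eta_2(z_2+d_2)\big)\ \ge\ a_g+\sum_i\alpha_{g,i}\eta_i(d_i-1)\ >\ \eta_0(z_0+d_0+2),$$
so $T(\mathbf z+\mathbf d)<-\eta_0$.

In the concave case, define
$$T(\boldsymbol\zeta)=\varphi_g\big(\eta_1(\zeta_1-d_1+1),\,\eta_2(\zeta_2-d_2+1)\big)-\eta_0(\zeta_0-d_0).$$
Monotonicity gives $T(\mathbf z+\mathbf d)\ge0$. Bob's tangent and (2) give
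$$T(\mathbf z')\ \le\ b_g-\sum_i\alpha_{g,i}\eta_i(d_i-1)-\eta_0(z_0'-d_0)\ <\ -\eta_0.$$

In either case, $T$ depends only on $g$, the units and $\mathbf d$, which both players know. Take a Boolean circuit, with negations, that approximates $T$ within $\eta_0/4$ and compares the result with $-\eta_0/2$. Its size is polynomial in the length of the numbers involved, and it gives different answers on Alice's triple $\mathbf z+\mathbf d$ and Bob's triple $\mathbf z'$. The players walk from its output to an input, always moving to a gate on which their values differ. They end at an error position. ∎

**The search.** We now come to the main step.

**Lemma 4.5.** *From a reading $d\le-3$ of a node $o$, the players can reach a solution or an error position of this reading.*

*Proof.* Let $\eta,z,z'$ belong to the given reading. We use induction on the stage of $o$.

If $o$ is a leaf, the players exchange their values of its variable. Either this is a solution, or $z'\ge z>z+d$. In the latter case both players know both integers and can name an error position. From now on, let $o$ be an inner node.

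*Step 1: further readings of $o$.* Let $\tilde b=b_o-\eta(z'-z-d)$. This number differs from $b_o$ by a multiple of $\Lambda\eta$, and $\lfloor\tilde b/\eta\rfloor=z+d$. Hence
$$\eta(|d|-1)<a_o-\tilde b<\eta(|d|+1).$$
Let $\tau_0$ be the least integer with $\eta(|d|+1)\le2^{\tau_0}\Lambda/4$. Since $|d|\ge3$, we have $\eta(|d|-1)>2^{\tau_0}\Lambda/16$. This gives $2^{\tau_0}<2^{p+1}$ by (1), and
$$2^{\tau_0}\Lambda/16<a_o-\tilde b<2^{\tau_0}\Lambda/4.$$
If Bob's value were $\tilde b$, the following would therefore hold:

$(*)$ *A reading of $o$ with a unit $\eta'\ge2^{\tau_0}$ is at most 0, and it is large if $\eta'=2^{\tau_0}$.*

For $\eta'\le\eta$, the values $\tilde b$ and $b_o$ give the same reading. For $\eta'>\eta$, Alice knows $\lfloor\tilde b/\eta'\rfloor=\lfloor(z+d)\eta/\eta'\rfloor$, and she sends its residue along with the reading. If it differs from Bob's residue, the players have an error position of the given reading and are done. So we may assume $(*)$ for every reading of $o$ that they take.

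*Step 2: levels and witnesses.* For the rest of the proof, regard all nodes outside the stage of $o$ as having no children. Let $\mu(g,u)$ be the sum, over all paths from $g$ down to $u$, of the product of the slopes along the path. Put $f(u)=\mu(o,u)$. The guide knows these numbers. They satisfy $f(o)=1$, $f(u)\le2^s$, and
$$\mu(g,u)=[g=u]+\sum_i\alpha_{g,i}\,\mu(g_i,u),\qquad f(g)\,\mu(g,u)\le f(u).\tag{3}$$

At *level* $\tau\ge\tau_0$, node $g$ is read with the largest unit $\eta_g$ such that
$$\eta_g\le2^{p+1}\qquad\text{and}\qquad f(g)\,\eta_g\le2^\tau.$$
The guide announces this unit. We write $d_g$ for the reading and put $\rho_g=\eta_g(d_g-1)$.

A *witness* at level $\tau$ is a node $h$ whose reading is large. Its unit is smaller than $2^{p+1}$, so maximality gives
$$f(h)\,\eta_h>2^{\tau-1}.\tag{4}$$
In particular, witnesses exist only at levels $\tau\le s+p$. By $(*)$, the node $o$ is a witness at level $\tau_0$. It now suffices to show that from a witness $h$, the players reach a solution or a witness at a higher level.

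*Step 3: a deficient node.* Let $\rho^+=\max(\rho_h,0)$ and
$$\beta(g)=\rho^+\mu(g,h)-3\sum_u\mu(g,u)\,\eta_u.$$
Call $g$ *deficient* if $\rho_g<\beta(g)$. Once $h$ and $g$ have been read, this is a property of the guide's input. By (3),
$$f(g)\sum_u\mu(g,u)\,\eta_u\le\sum_uf(u)\,\eta_u\le s2^\tau.\tag{5}$$

If $d_h\le-\Lambda/16$, then (4) and (5) give
$$f(h)\rho_h<-\tfrac{\Lambda}{32}\,2^\tau<-3s2^\tau\le f(h)\beta(h),$$
so $h$ is deficient. If $d_h\ge\Lambda/16$, the players read $o$. By (4), (5) and $(*)$,
$$\beta(o)\ge\big(\tfrac\Lambda{16}-1\big)2^{\tau-1}-3s2^\tau\ge0>\rho_o,$$
so $o$ is deficient.

*Step 4: descent.* At a deficient node, the players read its children, and the guide moves to a deficient child if there is one. They arrive at a deficient node $g$ without deficient children. If $\rho^+>0$, then $\beta(h)\le\rho_h$ and so $g\ne h$. Thus (3) yields $\beta(g)=-3\eta_g+\sum_i\alpha_{g,i}\beta(g_i)$ in all cases, and therefore
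$$\eta_g(d_g+2)=\rho_g+3\eta_g<\sum_i\alpha_{g,i}\,\beta(g_i)\le\sum_i\alpha_{g,i}\,\rho_{g_i}.$$

If $g$ lies in the stage of $o$, this is (2), and the players apply Lemma 4.4. Otherwise the sums are empty, so $d_g\le-3$. As $f(h)>0$, the descent has stayed among the descendants of $o$. Hence $g$ has a lower stage, and the players apply the induction hypothesis.

Unless they have found a solution, they now hold an error position of the reading of some node $u$ at level $\tau$. Lemma 4.3 gives a large reading of $u$ with a unit $2^t\eta_u$, where $t\ge1$. This unit is smaller than $2^{p+1}$, so it is the unit of $u$ at level $\tau+t$. Hence $u$ is a witness at that level. ∎

**Proof of Theorem 4.2.** Let $o$ be the output node and $\theta=\min_{x\in U^+}C(x)-2^{-p-1}$. The numbers $a_o-\theta$ and $\theta-b_o$ lie in $[2^{-p-1},2^{p+1}]$. The players exchange their binary logarithms, rounded up. If $j$ is the larger one, then
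$$2^{j-1}<a_o-b_o\le2^{j+1}.$$
They read $o$ with unit $2^{j-3}$. Then $z'-z\in[-16,-4]$, so the reading equals $z'-z$ and has no error position. All later states keep this initial exchange, and so Lemma 4.5 ends with a solution.

It remains to count the states. The recursion has depth at most $r$. A call that receives the unit $\eta$ only uses units between $\eta/(\Lambda2^s)$ and $2^{p+1}$. So all exponents of units, all levels, and the lengths of all integers are $O(p+s^2)$ in absolute value.

For each pending call, a state stores a constant number of nodes, levels, units, residues, digit positions, bits, and gates of the circuit from Lemma 4.4. Each item has $(s+p)^{O(1)}$ possible values. Each stored fact, including deficiency, concerns the input of one player, so the states have rectangles.

Within a call, order the states by level, then by the phase of the search, and then by the progress within the phase. Progress means moving to a child in one of the two circuits, lowering a digit position, or advancing in the recursive call. Every step leads to a later state and takes $O(\log(s+p))$ bits of communication. There are $(s+p)^{O(r)}$ states, and Lemma 3.2 completes the proof. ∎

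## 5 The Price of Alternation

### 5.1 The Theorem

For the lower bound it is convenient to regard the costs as the input. Consider an acyclic game without optional moves in which some moves are *priced* and all others are free. A *cost vector* assigns a $k$-bit number to each priced move. The *value* of the game is the least worst-case cost of a strategy of Player 0. The property "the value is at least $B$" is monotone in the bits of the cost vector.

**Theorem 5.1** (Budget Theorem)**.** *For all integers $1\le w\le k$ there are an acyclic game with $2w+4$ rounds and at most $2^{2k/w}(2k)^{O(1)}$ moves, and a number $B\le(w+3)2^k$, with the following property. Every monotone circuit that decides from a $k$-bit cost vector whether the value is at least $B$ has size at least $2^k/(2w)^{O(w)}$.*

### 5.2 The Game

We use the parameters
$$L=w+2,\quad n=2(w+1)(4w+1),\quad N=Ln,\quad M=\Big\lfloor\frac{2^k}{2(L+1)}\Big\rfloor,$$
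$$H=2^k-2M,\qquad B=(L+1)H.$$
The theorem is trivial if $M=0$, so assume $M\ge1$. Notice that $B\ge L2^k$ and $H\ge2^{k-1}$. We further put
$$\kappa=2^{k/w}\ge2,\qquad\lambda=4\kappa(nk+1),\qquad m=\lceil4\lambda RN\rceil,$$
where $R=\lceil c_0k\log_2(2k)\rceil$ for a large absolute constant $c_0$. Then $m\le2^{k/w}(2k)^{O(1)}$. Since $w\log_2(Nm+1)=k+O(w\log(2kR))$, we can choose $c_0$ such that
$$2^k(Nm+1)^w<2^R.\tag{6}$$

The *blocks* are the $N$ pairs $(\ell,q)\in\{1,\dots,L\}\times\mathbb Z_n$, where $\ell$ is the *layer*. The *root* is the block $v^*=(1,0)$. Each block $v$ has $m$ *slots* $(v,i)$, which are positions of Player 0. The moves are as follows.

- From the initial position, Player 1 takes a priced move to a slot of the root.
- From a slot $(v,i)$ outside the last layer, Player 0 chooses a block $u$ of the next layer and takes a free move to a position $(v,i,u)$. From there, Player 1 takes a priced move to a slot $(u,i')$.
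- From each slot of the last layer, a priced move leads to the target.

Every play contains $L+1$ priced moves. The game has $2L$ rounds and $O(Nnm^2)$ moves.

**Expensive instances.** An *expensive instance* $\xi$ selects for each block $v$ a slot index $i_v\in[m]$ and a *potential* $a_v\in\{0,\dots,M-1\}$. It defines the cost vector
$$c_\xi\big(v_0\to(v^*,i_{v^*})\big)=H-a_{v^*},$$
$$c_\xi\big((v,i_v,u)\to(u,i_u)\big)=H+a_v-a_u,$$
$$c_\xi\big((v,i_v)\to\text{target}\big)=H+a_v,$$
with cost 0 on all other priced moves. If Player 1 always moves to the selected slots, the potentials cancel and the play costs exactly $B$. So the value is at least $B$.

**Cheap instances.** A *label* consists of a potential $b\in\{0,\dots,2M-1\}$ and either the mark *inactive* or a pair $(q,j)\in\mathbb Z_n\times\{0,\dots,k-1\}$. The set $\Gamma$ of labels has size $2M(nk+1)$. A slot in layer $\ell$ with label $(b,q,j)$ is *active* and has *tag* $j$. If $\ell<L$, it *points to* the block $(\ell+1,q)$.

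A *cheap instance* $y$ assigns a label to every slot. Write $b(v,i)$ for the potential of the slot $(v,i)$. The cost vector $c_y$ is defined as follows.

- The initial move to $(v^*,i)$ costs $H-b(v^*,i)$ if this slot is active, and 0 otherwise.
- If $(v,i)$ is active and points to $u$, the move $(v,i,u)\to(u,i')$ costs $H+b(v,i)-b(u,i')$ if $(u,i')$ is active, and 0 otherwise.
- The move from an active slot with label $(b,q,j)$ to the target costs $2^j\lfloor(H+b)/2^j\rfloor-1$. This is less than $H+b$.
- All other priced moves cost $2^k-1$.

All costs lie in $[0,2^k)$. Let Player 0 follow the pointers. If the play visits only active slots, the potentials cancel and the play costs less than $B$. Otherwise the move into the first inactive slot costs 0, so the play costs less than $L2^k\le B$. Hence the value is less than $B$.

**Views.** For a pair $(\xi,y)$, the *view* of a block $v$ consists of $a_v$ and the label of the selected slot $(v,i_v)$. We apply the words "active", "tag" and "points to" to the block as well. Its *gap* is $\delta_v=b(v,i_v)-a_v$.

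**Definition 5.2.** A view on a set $I$ of blocks is *safe* if the following hold.

1. If $v^*\in I$, then $v^*$ is active and has gap 0.
2. If $v\in I$ points to $u\in I$, then $u$ is active and $\delta_u=\delta_v$.
3. If $v\in I$ is active and lies in the last layer, then $\delta_v>0$, and its tag is the highest digit in which $H+a_v$ and $H+a_v+\delta_v$ differ.
4. All active blocks in $I$ have gaps in $\{0,\dots,M-1\}$, and no two of them point to the same block.

It is *anchored* if, in addition, every active block in $I$ with gap 0 is reached from the root by pointers within $I$.

Restrictions of safe views are safe, but they need not stay anchored.

**Lemma 5.3.** *Let $e$ be a priced move. If the view of $(\xi,y)$ on the one or two blocks of $e$ is safe, then every digit that is 1 in $c_\xi(e)$ is also 1 in $c_y(e)$.*

*Proof.* This is clear if $c_\xi(e)=0$ or $c_y(e)=2^k-1$. In the remaining cases, the slots of $e$ are the selected ones. For a move into a slot, conditions 1 and 2 give $c_\xi(e)=c_y(e)$. For a move into the target, let $j$ be the tag. By condition 3, $c_y(e)$ agrees with $H+a_v$ in all digits from $j$ upwards, and its lower digits are all 1. ∎

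### 5.3 Proof of the Budget Theorem

We walk from the output of a small circuit to an input, maintaining an anchored view on at most $w$ blocks. The blocks with gap 0 form a path from the root, which is too short to reach the last layer. When part of this path is cut off from the root, we lower its potentials $a_v$, so that its gaps become positive. Lemma 5.3 then gives a contradiction at the input.

**Spread sets.** We need a variant of the full-range lemmas used in lifting [GGKS20, LMM+22]. It is important that the required number of slots does not depend on $|\Gamma|$. For a set $U$ of blocks, a labelling $y$ *matches* $\zeta=(i_u,\gamma_u)_{u\in U}$ if $y(u,i_u)=\gamma_u$ for all $u\in U$.

**Lemma 5.4.** *Let $\zeta$ be a random element of $([m]\times\Gamma)^U$. Suppose that for every non-empty $J\subseteq U$, each value of $\zeta|_J$ has probability at most $(\lambda/(m|\Gamma|))^{|J|}$. Then, with probability at least $1-2^{-R}$, a uniformly random labelling of the slots of $U$ matches some $\zeta$ in the support.*

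*Proof.* Give each slot an independent uniform colour from $[R]$. For a colour $c$, let
$$Z_c=(R|\Gamma|)^{|U|}\cdot\Pr_\zeta[\,y\text{ matches }\zeta\text{ and all slots of }\zeta\text{ have colour }c\,].$$
Then $\mathbb E Z_c=1$. If $\zeta$ and $\zeta'$ agree on exactly $t$ blocks, the event holds for both with probability 0 or $(R|\Gamma|)^{t-2|U|}$. For independent copies $\zeta,\zeta'$, we thus get
$$\mathbb EZ_c^2\le\sum_{J\subseteq U}(R|\Gamma|)^{|J|}\Pr[\zeta|_J=\zeta'|_J]\le(1+R\lambda/m)^N\le e^{1/4}.$$
By Chebyshev's inequality, $\Pr[Z_c=0]\le e^{1/4}-1<1/2$.

Fix a colouring for which the average over $c$ of $\Pr_y[Z_c=0]$ is at most $1/2$. The variables $Z_c$ now depend on disjoint sets of slots and are independent. By the inequality of arithmetic and geometric means, they all vanish with probability at most $2^{-R}$. ∎

We use the uniform measure on both kinds of instances. A non-empty set $P$ of expensive instances is *spread with core $\alpha$ on $I$* if

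- all members of $P$ restrict to $\alpha$ on $I$, and
- for uniform $\xi\in P$ and every $J$ disjoint from $I$, each value of $\xi|_J$ has probability at most $(\kappa/(mM))^{|J|}$.

The following decomposition is standard [GPW17].

**Lemma 5.5.** *Every set of expensive instances can be partitioned into spread sets whose cores have at most $w$ blocks, and a remainder of measure less than $2^{-k}$.*

*Proof.* Suppose that the set has measure at least $2^{-k}=\kappa^{-w}$. Choose a maximal $I$ such that some value $\alpha$ on $I$ has relative frequency at least $(\kappa/(mM))^{|I|}$. The empty set qualifies, so such an $I$ exists. The frequency is at most $\kappa^w/(mM)^{|I|}$, so $|I|\le w$. By maximality, the instances that extend $\alpha$ form a spread set. Remove them and repeat. ∎

**Discarding instances.** Suppose that a monotone circuit with nodes $g_1,\dots,g_S$, in topological order and with output $g_S$, accepts all expensive and rejects all cheap instances. Assume towards a contradiction that
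$$S\le\frac{M}{4w(2N+1)^w}.\tag{7}$$
We define decreasing sets $\mathcal X_t$ of expensive instances and $\mathcal Y_t$ of cheap instances. For $t=0$ they contain all instances.

To obtain $\mathcal X_t$, apply Lemma 5.5 to the members of $\mathcal X_{t-1}$ that $g_t$ accepts. Call the resulting spread sets the *pieces* of $g_t$. For a core $\alpha$ on $I$ and a non-empty $D\subseteq I$, let $\alpha-\delta\mathbf 1_D$ result from $\alpha$ by subtracting $\delta$ from the potentials in $D$. A piece with core $\alpha$ is *extreme* if there is a non-empty $D\subseteq I$ such that no piece of $g_t$ has a core $\alpha-\delta\mathbf 1_D$ with $\delta\ge1$. We discard the remainder and all extreme pieces.

There are at most $(2N+1)^w$ pairs $(I,D)$. For each pair, every line in direction $\mathbf 1_D$ contains at most one core that is extreme because of $D$. Every line also contains a value in which some potential in $D$ is 0, so there are at most $(w/M)(mM)^{|I|}$ lines. Hence the measure discarded at $g_t$ is at most
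$$2^{-k}+(2N+1)^w\,w/M.$$
By (7), the set $\mathcal X_S$ has measure at least $1/2$.

To obtain $\mathcal Y_t$, let $Y$ be the set of members of $\mathcal Y_{t-1}$ that $g_t$ rejects. A labelling $\gamma$ of at most $w$ slots is *heavy for $g_t$* if
$$\Pr[\,y\in Y\mid y\text{ extends }\gamma\,]>2^{-R}.$$
We discard every $y\in Y$ whose restriction to some set of at most $w$ slots is not heavy. This removes measure at most $(Nm+1)^w2^{-R}$. By (6) and (7), the set $\mathcal Y_S$ is non-empty.

**Walking down the circuit.** A *configuration* at $g_t$ consists of

- a set $P\subseteq\mathcal X_{t-1}$ of instances accepted by $g_t$, which is spread with a core $\alpha$ on a set $I$ of at most $w$ blocks, and
- a labelling $\gamma$ of the slots selected by $\alpha$, which is heavy for $g_t$,

such that the view on $I$ given by $\alpha$ and $\gamma$ is anchored.

**Lemma 5.6.** *Consider a configuration at $g_t$, and assign to each $\xi\in P$ a set $J(\xi)$ of at most $2w$ blocks. Then there are $\xi\in P$ and $y\in\mathcal Y_{t-1}$ such that $g_t$ rejects $y$ and the view of $(\xi,y)$ on $J(\xi)$ is safe.*

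*Proof.* The *frontier* $\Phi$ consists of the blocks outside $I$ to which a block of $I$ points, together with the root if it lies outside $I$. For $u\in\Phi$, let $\delta_u$ be the gap of the unique block that points to $u$, or 0 if $u$ is the root. The view is anchored, so a frontier block with $\delta_u=0$ lies in a layer at most $w+1<L$.

For $\sigma\in\mathbb Z_n$, let
$$T_\sigma=\{(\ell+1,q+\sigma):(\ell,q)\in\Phi,\ \ell<L\}.$$
A given block lies in $T_\sigma$ for at most $|\Phi|\le w+1$ values of $\sigma$. The set $I\cup\Phi\cup J(\xi)$ has at most $4w+1$ elements, so it meets $T_\sigma$ for at most $n/2$ values of $\sigma$. We can therefore fix $\sigma$ and a set $P'$ containing at least half of $P$, such that $T_\sigma$ avoids $I\cup\Phi\cup J(\xi)$ for all $\xi\in P'$.

For each block $u\notin I$, we prescribe a label $\gamma_u(a)$ as a function of its potential $a$.

- If $u\notin\Phi$, the label is inactive and has potential $a$.
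- If $u=(\ell,q)\in\Phi$, the label is $(a+\delta_u,\,q+\sigma,\,j)$. Here $j$ is the tag required by condition 3 if $\ell=L$, and $j=0$ otherwise.

Each function $\gamma_u$ is injective. For uniform $\xi\in P'$, let $\zeta=(i_u,\gamma_u(a_u))_{u\notin I}$. For non-empty $J$, each value of $\zeta|_J$ has probability at most
$$2\Big(\frac\kappa{mM}\Big)^{|J|}\le\Big(\frac\lambda{m|\Gamma|}\Big)^{|J|}.$$
Conditioning on $\gamma$ does not affect the slots of blocks outside $I$. Since $\gamma$ is heavy, Lemma 5.4 yields some $y\in\mathcal Y_{t-1}$ that is rejected by $g_t$, extends $\gamma$, and carries the prescribed labels for some $\xi\in P'$.

The view of $(\xi,y)$ on the complement of $T_\sigma$ is safe. Indeed, it agrees with the given view on $I$, and the other active blocks are exactly those of $\Phi$. These have the required gaps and tags. Those outside the last layer point to distinct blocks of $T_\sigma$, whereas the blocks of $I$ point into $I\cup\Phi$. As $J(\xi)$ avoids $T_\sigma$, the claim follows. ∎

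**Proof of Theorem 5.1.** There is a configuration at $g_S$ with $I=\varnothing$. The set $P=\mathcal X_S$ is spread because it has measure at least $1/2$ and $\kappa\ge2$. The empty labelling is heavy because $\mathcal Y_S$ is non-empty. Let $t$ be minimal such that there is a configuration at $g_t$.

Suppose first that $g_t$ is a leaf. By Lemma 5.6 it is not a constant, so it is a digit of the cost of some move $e$. Apply Lemma 5.6 with the blocks of $e$ as $J(\xi)$. The digit is 1 in $c_\xi(e)$ and 0 in $c_y(e)$, contrary to Lemma 5.3.

So $g_t$ is a conjunction or a disjunction. Each $\xi\in P$ lies in at most one piece of each of its two children. Let $J(\xi)$ consist of the blocks in the cores of these pieces, and take $\xi$ and $y$ from Lemma 5.6. As $g_t$ accepts $\xi$ and rejects $y$, so does one of its children $g_h$, where $h<t$.

Since $\xi\in\mathcal X_h$, it lies in a piece $Q$ of $g_h$ that is not extreme. Let $\alpha'$ on $I'$ be its core. Since $y\in\mathcal Y_h$, its restriction $\gamma'$ to the slots selected by $\alpha'$ is heavy for $g_h$. The view given by $\alpha'$ and $\gamma'$ is safe, because $I'\subseteq J(\xi)$.

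Let $D$ be the set of active blocks in $I'$ that have gap 0 and are not reached from the root within $I'$. If $D=\varnothing$, then $(Q,\gamma')$ is a configuration at $g_h$.

Otherwise, as $Q$ is not extreme, $g_h$ has a piece $Q'$ with core $\alpha'-\delta\mathbf 1_D$ for some $1\le\delta<M$. This core selects the same slots as $\alpha'$. Passing to it changes the gaps in $D$ from 0 to $\delta$ and leaves all other blocks unchanged. We check that the view stays safe.

- Conditions 1 and 3 are preserved, because $D$ contains neither the root nor a block of the last layer.
- Condition 4 is preserved, because $\delta<M$.
- For condition 2, let $v\in I'$ point to $u\in I'$. These blocks had the same gap, and $v$ is the only block pointing to $u$. So either both belong to $D$ or neither does.

By the choice of $D$, the new view is anchored. Thus $(Q',\gamma')$ is a configuration at $g_h$.

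In both cases we contradict the minimality of $t$, so (7) is false. Since $N=O(w^3)$ and $M\ge2^k/(4(L+1))$, we obtain $S\ge2^k/(2w)^{O(w)}$. ∎

The value of the game is computed by a numerical circuit with $O(w)$ stages, size $s\le2^{2k/w}(2k)^{O(1)}$ and precision $p=O(k)$. For fixed $w$ and large $k$, the lower bound exceeds $(s+p)^{w/3}$. Hence the exponent $O(r)$ in Theorem 4.2 is optimal.

## 6 Applications

### 6.1 Thresholds in Semirings

The usual numerical semirings become convex after a change of coordinates, so one stage suffices for them.

**Corollary 6.1.** *Let $C$ be a provenance circuit of size $s$.*

1. *Over the tropical or the Viterbi semiring, every threshold function of $C$ has a monotone circuit of size $s^{O(1)}$.*
2. *Over $(\mathbb R_{\ge0},+,\cdot)$, suppose that $\theta$ and all non-zero constants lie in $[2^{-2^p},2^{2^p}]$. Then a monotone circuit of size $(s+p)^{O(1)}$ separates the inputs with $C(x)\ge(1+2^{-p})\theta$ from those with $C(x)\le\theta$.*
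3. *Over $\mathbb N$, the function $[C(x)>\theta]$ has a monotone circuit of size $(s+\log(2\theta))^{O(1)}$, for every integer $\theta\ge1$.*

*Proof.* (1) We work in $\mathbb T$ and may assume $\theta<\infty$. Whether a node has cost 0 is decided by a monotone circuit of size $s$: read $\min$ as $\lor$, addition as $\land$, and the infinitary power as the identity. We can therefore treat all gates for the infinitary power as further variables.

Let $\mathbf c$ be the vector of finite constants. On every input, the cost is the minimum of $\langle\boldsymbol\nu,\mathbf c\rangle$ over a set of vectors $\boldsymbol\nu$ with entries in $\{0,\dots,2^s\}$, and this set does not depend on $\mathbf c$. Consider unknowns $\tilde{\mathbf c}\ge0$ and $\tilde\theta\ge0$. For each vector $\boldsymbol\nu$ with such entries, impose
$$\langle\boldsymbol\nu,\tilde{\mathbf c}\rangle\le\tilde\theta\ \text{ if }\langle\boldsymbol\nu,\mathbf c\rangle\le\theta,\qquad\langle\boldsymbol\nu,\tilde{\mathbf c}\rangle\ge\tilde\theta+1\ \text{ otherwise}.$$
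A large multiple of $(\mathbf c,\theta)$ satisfies this system. By Cramer's rule, a vertex of the polyhedron has $s^{O(1)}$ bits, and clearing denominators gives an integer solution of such length.

Use these integers as constants and threshold, replace the cost $\infty$ at the leaves by $\tilde\theta+1$, and negate all values. The result is a numerical circuit over $\max$ and $+$ with integer values of $s^{O(1)}$ bits. Theorem 4.2 applies with $r=1$.

(2) If the value 0 at the leaves is replaced by 1, all nodes have values at most $W=2^{2^{p+s}}$. Replace it instead by $\varepsilon=2^{-p-1}\theta/W\le1$. The output is a polynomial in $\varepsilon$ with non-negative coefficients, so it increases by at most $\varepsilon W=2^{-p-1}\theta$.

Now take binary logarithms of all values. The gates become $u+v$ and $\log_2(2^u+2^v)$. All values have absolute value $2^{O(s+p)}$, and the outputs on the two sets differ by at least $2^{-p-2}$. Again Theorem 4.2 applies with $r=1$.

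(3) Cap the constants at $\theta+1$ and use (2) with $p=\lceil\log_2\theta\rceil+1$. ∎

No bound on the degree of $C$ is needed, as the following example illustrates.

**Example 6.2.** Let $\lambda_1$ be the largest eigenvalue of the adjacency matrix $A$ of a graph on $n$ vertices, and let $\theta\in\{1,\dots,n\}$. The algebraic integer $\lambda_1-\theta$ has at most $n$ conjugates, all of absolute value at most $2n$. So it is either zero or at least $(2n)^{-n}$ in absolute value.

For a suitable $t=O(n\log n)$, the trace of $A^{2^t}$ is therefore at least $\theta^{2^t}$ if $\lambda_1\ge\theta$, and at most $\theta^{2^t}/2$ otherwise. Repeated squaring computes this trace by a small circuit. Hence the property $\lambda_1\ge\theta$ has monotone circuits of polynomial size. ⌟

### 6.2 Budgets in Games

We return to the functions of Definition 2.1.

**Corollary 6.3.**

1. *For every Büchi game, with arbitrary non-negative real costs, $\mathrm{Sum}_B$ has a monotone circuit of size $|E|^{O(1)}$.*
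2. *For an acyclic game with $r$ rounds, integer costs and an integer budget $B\ge2$, the function $\mathrm{Worst}_B$ has monotone circuits of size $O(B|E|)$ and of size $(|E|+\log B)^{O(r)}$.*
3. *For every $\varepsilon>0$, there are acyclic games with arbitrarily large $B$ and $|E|=(\log B)^{O(1)}$ for which $\mathrm{Worst}_B$ requires size $B^{1-\varepsilon}$. For every fixed $r\ge6$, there are arbitrarily large games with $r$ rounds for which it requires size $(|E|+\log B)^{\Omega(r)}$.*

*Proof.* (1) Give absent moves the cost $\infty$. By the Sum-of-Strategies Theorem [GLN24], the least total cost of a winning strategy is the tropical value of the fixed-point formula for the winning region. This value is a component of the greatest solution of $\mathbf Y=\mathbf Z^*(\mathbf Y)$. Here $\mathbf Z^*(\mathbf Y)$ is the least solution of a polynomial system with $|V|$ unknowns and $O(|E|)$ operations.

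Naaf [Naa21, Theorem 1] shows that a polynomial system $G$ with $n$ unknowns over an absorptive, fully continuous semiring, such as $\mathbb T$, has the least solution $G^n(\mathbf 0)$ and the greatest solution $G^n(G^n(\mathbf 1)^\infty)$. The first formula expresses $\mathbf Z^*$ by polynomials in $\mathbf Y$, so the second applies to it. We obtain a tropical circuit of size $O(|V|^2|E|)$ and use Corollary 6.1(1).

(2) For the first bound, introduce a gate for each position $v$ and each $b\le B$, saying that Player 0 wins from $v$ within budget $b$. It is a disjunction or conjunction over the moves from $v$.

For the second bound, cap the costs at $B+1$ and charge $B+1$ for an absent move. Backward induction computes the negated value by a numerical circuit over $+$, $\max$ and $\min$. If the game from $v$ needs exactly $j$ rounds, put the gates for $v$ into stage $2j-1$ or $2j$, according to the owner of $v$. Now apply Theorem 4.2.

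(3) In the game of Theorem 5.1, replace each priced move by a chain of $k$ positions of Player 0. At the $j$-th position, for $0\le j<k$, she advances either by a free optional move or by a detour of cost $2^j$. The optional move is present if digit $j$ of the cost is 0. This does not change the number of rounds.

Then $\mathrm{Worst}_{B-1}$ is the dual of the function in Theorem 5.1. Exchanging $\land$ with $\lor$ and 0 with 1 shows that the two functions have the same monotone complexity. For the first claim, take $w=\lceil\varepsilon'k/\log k\rceil$ with a sufficiently small $\varepsilon'>0$. For the second, take $w=\lfloor r/2\rfloor-2$. In both cases let $k$ grow. ∎

Combining the upper and the lower bound shows that the third operation discussed in [GLN24] cannot be avoided by a better choice of circuit.

**Corollary 6.4.** *There are acyclic games such that every tropical or Viterbi circuit that has $\mathrm{Worst}_B$ as a threshold function has size $2^{|E|^{\Omega(1)}}$, whatever its constants and threshold. Over $\mathbb N$, the same bound holds for the size plus the bit length of the threshold.*

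*Proof.* Combine Corollary 6.1 with Corollary 6.3(3). ∎

### 6.3 Mean-Payoff and Stochastic Games

In a *mean-payoff game*, costs may be negative, and Player 0 wants a long-run average cost of at most 0. In an *energy game*, she wants to keep the accumulated cost bounded from above. A *simple stochastic game* has positions of a maximiser, positions of a minimiser, and fair coins. The maximiser wins if he can reach a target with probability at least $1/2$.

**Corollary 6.5.** *Monotone circuits of size $2^{|E|^{\Omega(1)}}$ are required to decide*

1. *the winner of a mean-payoff or energy game, as a function of the optional moves, and*
2. *the winner of a simple stochastic game on an acyclic graph, as a function of the set of sinks that are targets.*

*Polynomial size suffices if only Player 0, or only the maximiser, has choices.*

*Proof.* (1) Take a game from the first claim of Corollary 6.3(3), with budget $B$. Replace the loop at the target by a move to $v_0$ of cost $-B$. Player 0 wins either of the two games exactly if $\mathrm{Worst}_B$ holds.

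(2) Take the game of Theorem 5.1 with $w=\lceil\varepsilon'k/\log k\rceil$, and let Player 1 be the maximiser. Consider a priced move $e$ that is followed by $j$ further priced moves. Replace it by a coin that either continues the play or enters a lottery with winning probability $c(e)/2^{k+j}$. The lottery is a chain of coins whose exits are sinks, and a sink is a target if the corresponding binary digit of this probability is 1.

By induction, a position with $j$ remaining priced moves now has its old value divided by $2^{k+j}$. An initial coin that leads either to $v_0$ or to a fixed lottery with probability $1-B/2^{k+L+1}$ moves the threshold to $1/2$.

For the upper bounds, a lone Player 0 wins exactly if she can reach a closed walk of some length $1\le\ell\le|V|$ and cost at most 0. For each $\ell$ and each starting position of the walk, the cost condition is a tropical threshold once a common constant is added to all costs. Reachability has polynomial monotone circuits. An acyclic stochastic game without a minimiser is a numerical circuit over $\max$ and $(u+v)/2$ whose values are multiples of $2^{-|V|}$. So Corollary 6.1 and Theorem 4.2 apply. ∎

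### 6.4 Limitations

Theorem 4.2 is a statement about circuit size. We have not optimised its polynomial and do not claim that the construction is practical. The lower bounds concern monotone representations. They say nothing about running times, since acyclic games are solved by backward induction.

Corollary 6.4 covers specific semirings and threshold tests, and some such restriction is necessary. With arbitrary semirings and arbitrary tests, a product of linear size could record the whole input in one semiring value and leave all the work to the test.

## 7 Conclusion

We have determined when a comparison with a budget can be expressed by a small Boolean provenance circuit. For the tropical, Viterbi and counting semirings the overhead is polynomial, because their computations are convex. Each alternation between convex and concave computation costs a further polynomial factor, and this cost is unavoidable. The two cost measures for Büchi games lie on opposite sides of this boundary: total costs have polynomial provenance circuits, while worst-case costs can require size nearly linear in the budget.

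One natural case remains open. The optimal reachability probability of a Markov decision process with cycles is a convex function of the target set, but it is given by a fixed point, and the descent in Lemma 4.5 uses acyclicity. We do not know whether its thresholds have monotone circuits of polynomial size.
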